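\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,lmodern,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\TC}{T_{\mathbb{C}}}
\newcommand{\im}{\mathbf{i}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

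\title{Embedding of Generalized Complex Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every generalized complex manifold is a closed submanifold, with the induced structure, of a Stein holomorphic Poisson manifold. Thus all generalized complex structures arise from holomorphic Poisson structures by reduction. The key step is that every generalized complex structure becomes real analytic after a global diffeomorphism and an exact $B$-field transformation. We also determine when the embedding can be chosen to be a Poisson transversal. For compact manifolds the only obstruction is a $K$-theory class of order at most two, which vanishes in dimension four. For compact group actions on compact manifolds, the embedding can be made equivariant.
\end{abstract}

\tableofcontents

\section{Introduction}

Generalized complex geometry \cite{Hitchin,Gualtieri} treats symplectic and complex manifolds on an equal footing. The basic examples lying between the two are the holomorphic Poisson manifolds $(P,\sigma)$, whose generalized complex structure has $\im$-eigenbundle
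\begin{equation}\label{eq:Lsigma}
L_\sigma=T^{0,1}P\oplus\{\sigma^\sharp\xi+\xi \mid \xi\in T^{*1,0}P\}.
\end{equation}
Locally there is little else. Building on work of Gualtieri \cite{Gualtieri} and Abouzaid--Boyarchenko \cite{AB}, Bailey \cite{Bailey} proved by a Nash--Moser argument that any generalized complex manifold is, near each point and up to a $B$-field, the product of a symplectic manifold and a holomorphic Poisson manifold. No such description holds globally. For instance, the connected sum of three copies of $\C P^2$ is generalized complex but neither complex nor symplectic \cite{CG} (see \cite{CKW} for more examples).

On the other hand, new structures can be obtained from known ones by reduction. Given a submanifold $M_0$ of a generalized complex manifold, and a group $G$ of symmetries acting freely and properly on $M_0$, Sti\'enon and Xu \cite{SX} found a condition under which $M_0/G$ inherits a generalized complex structure. In symplectic geometry, reduction is known to produce everything from a standard model: every compact symplectic manifold is a reduction of some $\R^{2N}$ \cite{GT}. This leads to the following question.

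\begin{quote}
Which generalized complex manifolds can be obtained by reduction from holomorphic Poisson manifolds?
\end{quote}

In this paper we show that all of them can, and that no quotient is needed. \emph{Every generalized complex manifold is a closed submanifold of a Stein holomorphic Poisson manifold, and its structure is the one induced in the sense of} \cite{SX} (Theorem~\ref{thm:main}). We make no assumption of compactness or regularity, and no $B$-field appears in the statement. As in \cite{SX}, the Courant bracket is untwisted, which is necessary for such an embedding to exist.

The best embeddings are the Poisson transversals, for which the normal directions are symplectic. Such an embedding is a global form of Bailey's theorem: it says that $M$ becomes holomorphic Poisson, up to a $B$-field, once it is thickened by a bundle of small symplectic balls. We give a necessary and sufficient condition for it to exist (Theorem~\ref{thm:transversal}). For compact $M$ the condition is the vanishing of a class of order at most two in a quotient of $KO^{-2}(M)$. It holds for structures of constant type and for all compact four-manifolds, and we exhibit a noncompact manifold on which it fails.

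Let us outline the approach. We first prove that \emph{every generalized complex structure is globally equivalent to a real analytic one} (Theorem~\ref{thm:analytic}). For this we adapt Malgrange's proof of the Newlander--Nirenberg theorem \cite{Malgrange}: we move the structure until it satisfies a gauge condition which, together with integrability, forms an analytic elliptic system. An analytic structure extends to a holomorphic Dirac structure on a complexification of $M$. This is not yet a Poisson structure, because it has a kernel, and the rank of the kernel may jump. We remove the kernel by adding variables. Here a topological obstruction appears, but it vanishes near the diagonal of $M\times M$, and that suffices for the main theorem. Bailey's theorem is not used.

The paper is organized as follows. Section 2 collects what we need about complex Dirac structures and submanifolds. Section 3 proves analyticity, and Section 4 the embedding theorems. In Section 5 we describe the obstruction to a transversal embedding. In Section 6 we treat group actions and return to reduction.

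The closest global result known to us is due to Bailey and Gualtieri \cite{BG}, who describe a generalized complex manifold by holomorphic Poisson charts glued by Morita equivalences. Here the charts are replaced by a single manifold. Holomorphic models near branes are studied in \cite{BCL2}. For real Dirac structures whose kernel has constant rank, the passage to a Poisson structure is the coisotropic embedding theorem of Cattaneo and Zambon \cite{CZ}. Our treatment of a jumping kernel is modelled on the theory of generating functions of Lagrangian immersions \cite{Latour}. For an embedding theorem in a similar spirit for almost complex manifolds, see \cite{DG}.

\paragraph{Notations}
We write $\TT M=TM\oplus T^*M$, with pairing $\ip{X+\xi}{Y+\eta}=\frac12(\xi(Y)+\eta(X))$ and projection $\rho$ onto $TM$. A subscript $\C$ denotes complexification, $W^0$ is the annihilator of $W$, and $\im=\sqrt{-1}$. For a 2-form $b$ and a bivector $\beta$ we set $e^b(X+\xi)=X+\xi+\iota_Xb$ and $e^\beta(X+\xi)=X+\beta^\sharp\xi+\xi$. ``Analytic'' means real analytic, and ``fine'' refers to the Whitney topologies.

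\section{Complex Dirac structures}

We refer to \cite{Gualtieri,SX} for background. A \emph{complex Dirac structure} on $M$ is a maximal isotropic subbundle $L\subset\TT_\C M$ closed under the Courant bracket. If $b$ is a closed complex 2-form, then $e^bL$ is another one. A generalized complex structure $J$ is determined by its $\im$-eigenbundle, which can be any complex Dirac structure with $L\cap\bar L=0$.

The backward image of a complex Dirac structure $\Lambda$ on $N$ under $f:M\to N$ is
$$f^!\Lambda=\{X+f^*\eta\mid f_*X+\eta\in\Lambda\}.$$
It is maximal isotropic at each point, and it is a Dirac structure if $f$ is a submersion. One has $(g\circ f)^!=f^!g^!$ and $f^!e^b\Lambda=e^{f^*b}f^!\Lambda$.

\begin{example}
Let $Z$ be a complex manifold and $\LL\subset T^{1,0}Z\oplus T^{*1,0}Z$ a holomorphic Dirac structure. Then $\widehat\LL=\LL\oplus T^{0,1}Z$ is a complex Dirac structure. If $\LL\cap T^{1,0}Z=0$, then $\LL$ is the graph of a holomorphic Poisson structure $\sigma$, and $\widehat\LL=L_\sigma$.
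\end{example}

\begin{defn}
Let $f:(M,L)\to(N,\Lambda)$ be a smooth map between manifolds with complex Dirac structures.
\begin{enumerate}
\item $f$ is \emph{split} if there is a smooth bundle map $\lambda:L\to f^*\Lambda$ of the form $\lambda(X+\xi)=f_*X+\eta$, where $f^*\eta=\xi$.
\item $f$ is \emph{transverse} if $L=f^!\Lambda$ and $f_*\TC M+\rho(\Lambda)=\TC N$ along $f$. The second condition says that $f^*$ is injective on $\Lambda\cap\TC^*N$.
\end{enumerate}
\end{defn}

The next lemma compares these notions with those of \cite{SX}, in the case of the trivial group (see also \cite{BB,BS}).

\begin{lem}\label{lem:split}
\begin{enumerate}
\item A split map satisfies $L=f^!\Lambda$. Transverse maps are split, and a composition of split maps is split.
\item Let $f:M\hookrightarrow N$ be an embedding, let $\Lambda$ be the eigenbundle of a generalized complex structure $J_N$, and let $L=f^!\Lambda$ be generalized complex. Put $W=TM\oplus T^*N|_M$. Then $f$ is split if and only if every element of $\TT M$ is the projection of a value of a smooth local section of $W\cap J_NW$. It is transverse if and only if $J_N(TM)^0\cap W=0$.
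\end{enumerate}
\end{lem}

\begin{proof}
(1). If $f$ is split then $L\subset f^!\Lambda$, and both are maximal isotropic. If $f$ is transverse, the pairs $(X,\eta)$ with $f_*X+\eta\in\Lambda$ form the kernel of a surjective bundle map $\TC M\oplus f^*\Lambda\to f^*\TC N$. This smooth bundle maps isomorphically onto $L$, and the inverse gives $\lambda$. The last assertion is clear.

(2). If $f$ is split, then $\RE\lambda(L)$ is a smooth $J_N$-stable subbundle of $W$ projecting isomorphically onto $\TT M$. Conversely, a local section $\zeta$ of $W\cap J_NW$ gives the section $\zeta-\im J_N\zeta$ of $\Lambda\cap W_\C$. By assumption the projections of such sections span $L$. This defines $\lambda$ locally, and we patch with a partition of unity.

Transversality means $\Lambda\cap(TM)^0_\C=0$, which follows from $J_N(TM)^0\cap W=0$. Conversely, let $f$ be transverse and let $\eta\in(TM)^0$ satisfy $J_N\eta\in W$. Then $\eta-\im J_N\eta$ projects to a purely imaginary element of $L$, hence to zero. So it lies in $\Lambda\cap(TM)^0_\C$, and $\eta=0$.
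\end{proof}

The two conditions in (2) are the hypotheses of \cite[Theorem 4.6]{SX} and \cite[Corollary 4.12]{SX} respectively. The second one says that $M$ is a Poisson transversal for the real Poisson structure underlying $J_N$.

We shall use two simple sources of split maps.

\begin{lem}\label{lem:exact}
Assume that $(M,L)$ has a split, respectively transverse, closed embedding into a Stein holomorphic Poisson manifold. Then so does $(M,e^{d\alpha}L)$ for every $\alpha\in\Omega^1(M)$.
\end{lem}

\begin{proof}
Let $f:M\to P$ be the embedding. Using the coordinates $y_k$ of an embedding $M\to\R^r$, write $\alpha=\sum x_k\,dy_k$. Then $u=(x,y):M\to\C^{2r}$ pulls the holomorphic symplectic form $\Omega_0=\sum dz_k\wedge dw_k$ back to $d\alpha$. The structure \eqref{eq:Lsigma} of $\Omega_0^{-1}$ is the graph of $\Omega_0$. Hence $(f,u):M\to P\times\C^{2r}$ is split, by
$$X+\xi+\iota_Xd\alpha\longmapsto\big(\lambda(X+\xi),\;u_*X+\iota_{u_*X}\Omega_0\big).$$
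It is transverse if $f$ is, since the graph of $\Omega_0$ contains no nonzero covector.
\end{proof}

For $c\in\C^*$ put $L_c=\{X+c\xi\mid X+\xi\in L\}$. Scaling the covectors preserves the Courant bracket. So if $L$ is generalized complex and $c$ is real, $L_c$ is generalized complex.

\begin{lem}\label{lem:diagonal}
The diagonal embedding $(M,L)\to(M\times M,\;L_{1/2}\oplus L_{1/2})$ is split.
\end{lem}

\begin{proof}
Take $\lambda(X+\xi)=(X+\frac12\xi,\;X+\frac12\xi)$.
\end{proof}

\section{Analyticity of generalized complex structures}

By Whitney's theorem \cite{Whitney}, we may regard $M$ as a closed analytic submanifold of some $\R^r$. The induced metric is analytic. It gives Euclidean metrics and a connection $\nabla$ on $\TT M$ and its tensor bundles, and $\nabla$ preserves $\ip{\cdot}{\cdot}$.

Let $\mathcal{Z}\to M$ be the bundle of linear generalized complex structures. A section $J$ of $\mathcal{Z}$ is integrable when its Nijenhuis tensor
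$$\mathcal{N}_J(e_1,e_2)=[Je_1,Je_2]-[e_1,e_2]-J\big([Je_1,e_2]+[e_1,Je_2]\big)$$
vanishes. We use the bracket in the form $[X+\xi,Y+\eta]=[X,Y]+\mathrm{Lie}_X\eta-\iota_Yd\xi$. For $J\in\mathcal{Z}_x$ and $\xi\in T_x^*M$, consider the linear maps
\begin{equation}\label{eq:symbols}
0\longrightarrow\R^2\xrightarrow{\ \sfa_\xi\ }\TT_xM\xrightarrow{\ \sfb_\xi\ }T_J\mathcal{Z}_x\xrightarrow{\ \sfc_\xi\ }\mathrm{Hom}(\TT_xM\otimes\TT_xM,\TT_xM).
\end{equation}
Here $\sfc_\xi$ is the symbol of the first order operator $J\mapsto\mathcal{N}_J$, and
$$\sfa_\xi(s,t)=s\xi+tJ\xi,\qquad \sfb_\xi(v)=AJ-JA,\quad\text{where}\quad Aw=2\ip{v}{w}\xi-2\ip{\xi}{w}v.$$
Note that $Aw=[fv,w]$ at $x$ whenever $f(x)=0$ and $d_xf=\xi$. All three maps are linear in $\xi$ and analytic in $(x,J)$.

\begin{lem}\label{lem:symbols}
The sequence \eqref{eq:symbols} is exact for $\xi\ne0$.
\end{lem}

\begin{proof}
This is the ellipticity of Gualtieri's deformation complex \cite{Gualtieri}. Let $L$ be the $\im$-eigenspace of $J$. Identify $\R^2$, $\TT_xM$ and $T_J\mathcal{Z}_x$ with $\C$, $L^*$ and $\wedge^2L^*$ by
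$$(s,t)\mapsto s-\im t,\qquad v\mapsto\ip{v}{\cdot}|_L,\qquad S\mapsto\ip{S\,\cdot}{\cdot}|_{L\times L}.$$
Then $\sfa_\xi$ and $\sfb_\xi$ become nonzero multiples of the exterior product with $\xi_L=\xi\circ\rho|_L$. For $e_1,e_2,e_3\in L$ one finds
$$\ip{(\sfc_\xi S)(e_1,e_2)}{e_3}=2\im\big(\xi_L(e_1)\ip{Se_2}{e_3}-\xi_L(e_2)\ip{Se_1}{e_3}+\xi_L(e_3)\ip{Se_1}{e_2}\big),$$
and these values determine $\sfc_\xi S$. Since $\xi$ is real and $L+\bar L$ is the whole space, $\xi_L\neq0$. The lemma follows from the exactness of the Koszul complex.
\end{proof}

Fix a generalized complex structure $J$ with eigenbundle $L$. If a section $v=Y+\alpha$ of $\TT M$ is small in the fine $C^1$ topology, then $\varphi_v=\exp\circ Y$ is a diffeomorphism of $M$. Let $J_v$ be the generalized complex structure with eigenbundle
$$e^{-d\alpha}\varphi_v^!L.$$
Its value at a point is a smooth function of the 1-jet of $v$ at that point. The derivative of $v\mapsto J_v$ at $0$ is the commutator of $[v,\cdot\,]$ with $J$, so its symbol is $\sfb_\xi$.

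We now introduce the gauge condition. In local coordinates $x^k$, and with stars denoting Euclidean adjoints, put
$$h_v=\sum_k\sfa_{dx^k}^*(\nabla_kv),\qquad\qquad \mathcal{G}(J',h)=\sum_k\Big(\sfb_{dx^k}^*(\nabla_kJ')+\sfa_{dx^k}(\partial_kh)\Big).$$
In the first formula $\sfa$ is evaluated at $J$. In the second, $J'$ is any section of $\mathcal{Z}$, $h$ is any map $M\to\R^2$, and $\sfa,\sfb$ are evaluated at $J'$. Both expressions are independent of the coordinates. The operator $\mathcal{G}$ does not involve $J$, and its coefficients are analytic. Finally, set
$$\QQ(v)=\mathcal{G}(J_v,h_v).$$
This is a quasilinear second order operator on sections of $\TT M$, with smooth coefficients. At $v=0$ its symbol is $\sfb_\xi^*\sfb_\xi+\sfa_\xi\sfa_\xi^*$, which is positive definite by Lemma~\ref{lem:symbols}. Hence $\QQ$ is strongly elliptic on a fine neighborhood of $0$.

\begin{prop}\label{prop:gauge}
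Every fine $C^2$ neighborhood of $0$ contains a smooth section $v$ such that $\QQ(v)$ is analytic.
\end{prop}

\begin{proof}
We combine the implicit function theorem with Whitney's approximation scheme. View $\TT M$ as a subbundle of $M\times\R^{2r}$, and let $\pi$ be the orthogonal projection onto it. Call a map $\R^r\to\R^{2r}$ \emph{entire} if it extends holomorphically to $\C^r$. Put
$$K_j=\{x\in M\mid |x|\le j\},\qquad U_j=\{z\in\C^r\mid|\RE z|+|\IM z|\le j\}.$$
We construct small smooth sections $v_j$ and entire maps $A_j$ with $\QQ(v_j)=\pi A_j$ near $K_j$, starting from $v_{-1}=0$ and $A_{-1}=0$.

Given $v_j$ and $A_j$, choose a compact domain $D\subset M$, with smooth and possibly empty boundary, whose interior contains $K_{j+1}$. Choose a compactly supported smooth map $u:\R^r\to\R^{2r}$ which vanishes near the ball $\{|x|\le j\}$ and equals $\QQ(v_j)-\pi A_j$ on $D$. Its convolutions $u_t$ with the heat kernel are entire. As $t\to0$ they tend to $u$ in $C^\infty$. They also tend to $0$ uniformly on $U_j$, because $|\RE z-y|-|\IM z|$ has a positive lower bound for $z\in U_j$ and $y\in\operatorname{supp}u$.

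For large $k$, $\QQ$ is a smooth map from a neighborhood of $v_j$ in the Sobolev space $H^{k+2}(D)$ to $H^k(D)$. The Dirichlet problem for a strongly elliptic system is Fredholm, so the derivative of $\QQ$ at $v_j$ has closed range of finite codimension. The sections $\pi A$ with $A$ entire are dense in $H^k(D)$. Hence this range has a complement $\pi\mathcal{S}$, where $\mathcal{S}$ is a finite dimensional space of entire maps. Then $(v,s)\mapsto\QQ(v)-\pi s$ is a submersion at $(v_j,0)$, where it takes the value $\pi(A_j+u)$. For small $t$ we can therefore solve
$$\QQ(v)=\pi(A_j+u_t+s)\quad\text{on }D,$$
with $(v,s)\to(v_j,0)$ as $t\to0$. By elliptic regularity $v$ is smooth in the interior of $D$. Take a cutoff function $\chi$ supported there and equal to $1$ near $K_{j+1}$, and set
$$v_{j+1}=v_j+\chi\,(v-v_j),\qquad A_{j+1}=A_j+u_t+s.$$

Let $\varepsilon$ be a prescribed positive continuous function on $M$. Taking $k$ large and then $t$ small, we arrange that the $(j+3)$-jet of $v_{j+1}-v_j$ is bounded by $2^{-j-2}\varepsilon$, and that $|A_{j+1}-A_j|\le2^{-j}$ on $U_j$. Then $v_j$ converges locally in $C^\infty$ to a section $v$ whose 2-jet is bounded by $\varepsilon$. The $A_j$ converge to an entire map $A$, and $\QQ(v)=\pi A$.
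\end{proof}

\begin{thm}\label{thm:analytic}
Let $L$ be a generalized complex structure on $M$. There exist a diffeomorphism $\varphi$ of $M$ and a real 1-form $\alpha$ such that $e^{-d\alpha}\varphi^!L$ is real analytic.
\end{thm}

\begin{proof}
Take $v$ as in Proposition~\ref{prop:gauge} and put $q=\QQ(v)$. The pair $(J',h)=(J_v,h_v)$ is a smooth solution of the first order system
\begin{equation}\label{eq:system}
\mathcal{N}_{J'}=0,\qquad \mathcal{G}(J',h)=q,
\end{equation}
whose coefficients and right hand side are analytic. The symbol of this system is
$$(S,\dot h)\longmapsto\big(\sfc_\xi S,\;\sfb_\xi^*S+\sfa_\xi\dot h\big).$$
We claim that it is injective for $\xi\neq0$. Suppose that both components vanish. The vectors $\sfb_\xi^*S$ and $\sfa_\xi\dot h$ are orthogonal because $\sfb_\xi\sfa_\xi=0$, so each of them is zero. By Lemma~\ref{lem:symbols}, $\dot h=0$ and $S$ lies in the image of $\sfb_\xi$. Since $\sfb_\xi^*S=0$, we get $S=0$.

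In analytic local coordinates, write \eqref{eq:system} as $F(x,w,\partial w)=0$, where $w=(J',h)$. Then $w$ also satisfies
$$\sum_k\Big(\frac{\partial F}{\partial(\partial_kw)}\Big)^{\!*}\,\frac{d}{dx^k}\,F(x,w,\partial w)=0.$$
This is a determined analytic system of second order, and the claim shows that it is strongly elliptic at $w$. Smooth solutions of analytic elliptic systems are analytic \cite{Morrey}. Hence $J_v$ is analytic.
\end{proof}

\begin{rmk}
The unknown $h$ accounts for the sections $df$ and $J\,df$, which generate symmetries of $J$. Without it $\QQ$ would not be elliptic. The section $v$ itself is in general only smooth; it does not occur in \eqref{eq:system}.
\end{rmk}

\section{Embedding using Dirac structures}

Let $V$ and $E$ be complex vector bundles over the same base, and let $\Lambda\subset V\oplus V^*$ be a maximal isotropic subbundle. Then $\Lambda\oplus E$ is maximal isotropic in $(V\oplus E)\oplus(V\oplus E)^*$. It is the backward image of $\Lambda$ under the projection $V\oplus E\to V$.

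\begin{defn}
$\Lambda$ is \emph{stably Poisson} if there exist a bundle $E$ and a section $b$ of $\wedge^2(V\oplus E)^*$ such that $e^b(\Lambda\oplus E)$ is the graph of a bivector. Explicitly, for $X+\xi\in\Lambda$ and $e\in E$,
\begin{equation}\label{eq:sp}
\xi+\iota_{(X,e)}b=0\quad\Longrightarrow\quad X=0\ \text{ and }\ e=0.
\end{equation}
\end{defn}

This condition involves no derivatives, and \eqref{eq:sp} is open in $\Lambda$ and $b$. Being stably Poisson is invariant under automorphisms of $V$ and under $e^{b_0}$ for any section $b_0$ of $\wedge^2V^*$.

If $\eta$ and $y$ are linear maps on a vector bundle with values in $V^*$ and $V$, we write $\eta\wedge y$ for the 2-form $(w,w')\mapsto\eta(w)(y(w'))-\eta(w')(y(w))$.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item If $\Lambda$ is stably Poisson, one can choose $(E,b)$ so that $b|_V=0$.
\item If $\rho(\Lambda)$ has constant rank, then $\Lambda$ is stably Poisson.
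\item For every holomorphic Poisson manifold, $L_\sigma$ is stably Poisson.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Let $b_0=b|_V$. Replace $E$ by $E'=E\oplus V\oplus V^*$, with elements $(e,y,\eta)$, and replace $b$ by
$$b'=b-(\eta+\tfrac12\iota_Xb_0)\wedge(y+X).$$
Then $b'|_V=0$. The shear $(y,\eta)\mapsto(y+X,\eta+\frac12\iota_Xb_0)$ preserves $\Lambda\oplus E'$ and identifies $b'$ with $b-\eta\wedge y$. As $\eta\wedge y$ is nondegenerate on $V\oplus V^*$, condition \eqref{eq:sp} still holds.

(2). Put $R=\rho(\Lambda)$. Then $\Lambda=e^{b_0}(R\oplus R^0)$ for some $b_0$, and we may assume $b_0=0$. Choose a projection $V\to R$, take $E=R^*$, and let $b$ be the pullback of the canonical symplectic form of $R\oplus R^*$.

(3). Take $R=T^{0,1}P$, project along $T^{1,0}P$, and define $E$ and $b$ as in (2).
\end{proof}

The next lemma will remove the obstruction in the main theorem.

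\begin{lem}\label{lem:double}
Let $L$ be a generalized complex structure on $M$ and $V=\TC M$. For all $c_1,c_2\in\C^*$, the subbundle $L_{c_1}\oplus L_{c_2}$ of $(V\oplus V)\oplus(V\oplus V)^*$ is stably Poisson.
\end{lem}

\begin{proof}
Multiplication by $s\in\C^*$ on $V$ carries $L_c$ to $L_{c/s^2}$. So we may assume $c_1=1$ and $c_2=-1$. Take $E=\bar L\oplus V^*$, with elements $(Y+\zeta,\eta)$, and
$$b=\eta\wedge(X_1-X_2-Y)-\tfrac12\,\zeta\wedge(X_1+X_2).$$
An element of $L_1\oplus L_{-1}$ has the form $(X_1+\xi_1,X_2-\xi_2)$ with $w_k=X_k+\xi_k\in L$. The equation in \eqref{eq:sp} has four components:
\begin{gather*}
X_1-X_2=Y,\qquad \xi_1+\eta-\tfrac12\zeta=0,\qquad -\xi_2-\eta-\tfrac12\zeta=0,\\
-\eta(Y')+\tfrac12\zeta'(X_1+X_2)=0,\quad\forall\,Y'+\zeta'\in\bar L.
\end{gather*}
The first three give $w_1-w_2=Y+\zeta$ and $\eta=-\frac12(\xi_1+\xi_2)$. The last one then says that $w_1+w_2$ is orthogonal to $\bar L$, and so belongs to $\bar L$. Since $L\cap\bar L=0$, we obtain $w_1=w_2=0$, and hence $Y+\zeta=0$ and $\eta=0$.
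\end{proof}

\begin{prop}\label{prop:embed}
Let $L$ be an analytic generalized complex structure on $M$ which is stably Poisson. Then $(M,L)$ has a transverse, totally real, closed embedding into a Stein holomorphic Poisson manifold.
\end{prop}

\begin{proof}
Choose $(E,b)$ with $b|_{\TC M}=0$. Approximating a classifying map, we may assume that $E\subset M\times\C^m$ is the image of an analytic idempotent matrix. Then $b$ is the restriction of a form
$$\sum_kdz_k\wedge\gamma_k+\tfrac12\sum_{k,l}c_{kl}\,dz_k\wedge dz_l,$$
where the $\gamma_k$ are complex 1-forms on $M$ and the $c_{kl}=-c_{lk}$ are functions. Since \eqref{eq:sp} is open, fine approximation allows us to take them analytic.

Let $i:M\to Z$ be a complexification of $M$. After shrinking $Z$, the idempotent, the $\gamma_k$ and the $c_{kl}$ extend holomorphically, and $L$ extends to a holomorphic subbundle $\LL\subset T^{1,0}Z\oplus T^{*1,0}Z$. Isotropy and involutivity of $\LL$ are holomorphic equations which hold along $M$. So $\LL$ is a holomorphic Dirac structure. The map $i$ is transverse for $L$ and $\widehat\LL$, because $\TC M$ is a complement of $T^{0,1}Z$, and $\LL|_M=L$ under the resulting identification of $\TC M$ with $T^{1,0}Z|_M$.

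Let $p:\mathcal{E}\to Z$ be the extension of $E$, a holomorphic subbundle of $Z\times\C^m$. On its total space consider the closed holomorphic 2-form
\begin{equation}\label{eq:Omega}
\Omega=d\Big(\sum_kz_k\gamma_k+\tfrac12\sum_{k,l}c_{kl}\,z_k\,dz_l\Big).
\end{equation}
Let $j:M\to\mathcal{E}$ be $i$ followed by the zero section. Along $j(M)$ the holomorphic tangent bundle of $\mathcal{E}$ is $\TC M\oplus E$, the form $\Omega$ equals $b$, and the holomorphic Dirac structure $e^\Omega p^!\LL$ equals $e^b(L\oplus E)$. Therefore $e^\Omega p^!\LL$ is the graph of a holomorphic Poisson structure $\sigma$ on a neighborhood $P$ of $j(M)$. A closed totally real submanifold has a basis of Stein neighborhoods \cite{Grauert,HW}, so we may take $P$ to be Stein.

We have $L_\sigma=e^\Omega p^!\widehat\LL$ and $j^*\Omega=0$. Hence $j^!L_\sigma=i^!\widehat\LL=L$. Finally $\rho(L_\sigma)=p_*^{-1}\rho(\widehat\LL)$, so $j$ is transverse because $i$ is.
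\end{proof}

\begin{thm}\label{thm:transversal}
For a generalized complex manifold $(M,L)$, the following assertions are equivalent.
\begin{enumerate}
\item $L$ is stably Poisson.
\item $(M,L)$ has a transverse closed embedding into a Stein holomorphic Poisson manifold.
\item $(M,L)$ has a transverse embedding into a holomorphic Poisson manifold.
\end{enumerate}
\end{thm}

\begin{proof}
\begin{description}
\item[1 $\Rightarrow$ 2] The analytic structure $L'=e^{-d\alpha}\varphi^!L$ of Theorem~\ref{thm:analytic} is again stably Poisson. Apply Proposition~\ref{prop:embed} to $L'$, and then Lemma~\ref{lem:exact} to $\varphi^!L=e^{d\alpha}L'$.
\item[2 $\Rightarrow$ 3] This is trivial.
\item[3 $\Rightarrow$ 1] The map $L_\sigma|_M\to\TC P/\TC M$ is surjective. The image of a splitting is an isotropic subbundle $\{Y+\zeta(Y)\mid Y\in F\}$, where $F$ is a complement of $\TC M$ in $\TC P|_M$. By isotropy there is a 2-form $b$ on $\TC P|_M$ with $b|_{\TC M}=0$ and $\iota_Yb=\zeta(Y)$ for $Y\in F$. Then $e^{-b}L_\sigma|_M$ contains $F$ and has backward image $L$, so it equals $L\oplus F$. By Lemma~\ref{lem:linear}(3), $L\oplus F$ is stably Poisson, and hence so is $L$.\qedhere
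\end{description}
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $(M,J)$ be any generalized complex manifold. There exist a Stein manifold $P$, a holomorphic Poisson structure $\sigma$ on $P$ and a closed embedding $M\hookrightarrow P$ which is split for $J$ and $L_\sigma$. In particular, $J$ is the reduction of $L_\sigma$ to the submanifold $M$ in the sense of \cite[Theorem 4.6]{SX}.
\end{thm}

\begin{proof}
Let $L$ be the eigenbundle of $J$. By Lemma~\ref{lem:double}, the generalized complex structure $L_{1/2}\oplus L_{1/2}$ on $M\times M$ is stably Poisson along the diagonal. Extending $E$ and $b$, we see that it is stably Poisson on an open neighborhood $N$ of the diagonal. Theorem~\ref{thm:transversal} gives a transverse closed embedding of $N$ into a Stein holomorphic Poisson manifold $P$. The composition $M\to N\to P$ is a closed embedding, and it is split by Lemmas~\ref{lem:diagonal} and~\ref{lem:split}.
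\end{proof}

Theorem~\ref{thm:transversal} and Lemma~\ref{lem:linear}(2) give the following.

\begin{cor}
Every generalized complex manifold of constant type is a Poisson transversal in a Stein holomorphic Poisson manifold.
\end{cor}

\begin{cor}\label{cor:bailey}
Assume that $(M,L)$ is stably Poisson. Then there exist a real vector bundle $p:\nu\to M$ and, near the zero section, a closed real 2-form $\omega$ which is nondegenerate on the fibers, with the following property. Near the zero section, $e^{\im\omega}p^!L$ is the transform of a holomorphic Poisson structure by a closed real 2-form.
\end{cor}

\begin{proof}
By the normal form theorem of \cite{BCL}, a neighborhood of a Poisson transversal $(M,L)$ in a generalized complex manifold is isomorphic, through a diffeomorphism and a $B$-field, to a model $e^{\im\omega}p^!L$ of this form on the normal bundle. Apply this to the embedding of Theorem~\ref{thm:transversal}.
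\end{proof}

\begin{rmk}
By Lemma~\ref{lem:linear}(2), every $L$ is stably Poisson over a point, hence near that point. So the local case of Corollary~\ref{cor:bailey} has no hypothesis. It is Bailey's theorem up to a symplectic factor, obtained here without the Nash--Moser method.
\end{rmk}

\section{Description of the obstruction}

We now show that the condition in Theorem~\ref{thm:transversal} is topological. Homotopies of subbundles are understood to be through maximal isotropic subbundles.

\begin{prop}\label{prop:homotopy}
Over a compact base, $\Lambda\subset V\oplus V^*$ is stably Poisson if and only if $\Lambda\oplus E$ is homotopic to $V^*\oplus E^*$ for some bundle $E$.
\end{prop}

\begin{proof}
If \eqref{eq:sp} holds, then $\Lambda\oplus E$ and $V^*\oplus E^*$ are both complementary to the graph of $-b$. The isotropic complements of a maximal isotropic subbundle form an affine space, so the two are homotopic.

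For the converse, note that $V^*\oplus E^*$ is the graph of the zero bivector. It therefore suffices to show that being stably Poisson is invariant under homotopy. Two nearby maximal isotropic subbundles of $V\oplus V^*$ differ by an orthogonal automorphism close to the identity. Such an automorphism is a product of some $e^{b_0}$, an automorphism of $V$, and some $e^\beta$. Only the last factor needs attention.

Let $(E,b)$ satisfy \eqref{eq:sp} for $\Lambda$. On $V\oplus E\oplus V\oplus V^*$, with elements $w=(X,e,y,\eta)$, define
$$b'(w,w')=b\big((X-y,e),(X'-y',e')\big)+\eta'(y)-\eta(y')-\eta'(\beta^\sharp\eta).$$
Suppose that $X+\xi\in e^\beta\Lambda$ and $\xi+\iota_wb'=0$. The components of this equation give
$$\xi+\iota_{(X-y,e)}b=0,\qquad\eta=\xi,\qquad y=\beta^\sharp\eta.$$
Thus $X-y+\xi=e^{-\beta}(X+\xi)$ lies in $\Lambda$, and \eqref{eq:sp} yields $X=y$ and $e=0$. Then $\xi=0$, and so $w=0$. Hence $e^\beta\Lambda$ is stably Poisson.
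\end{proof}

Let $M$ be compact. Recall from \cite{Gualtieri} that, after applying $e^b$ for some real 2-form $b$, not necessarily closed, $J$ preserves the graphs $C_\pm$ of $\pm g$ for a Riemannian metric $g$. Projecting $C_\pm$ to $TM$ gives two almost complex structures $J_\pm$, well defined up to homotopy.

The group $KO^{-2}(M)=[M,O/U]$ consists of classes $[I,I']$ of pairs of complex structures on a real vector bundle. A class vanishes exactly when $I$ and $I'$ become homotopic after the same complex bundle is added to both \cite{Karoubi}. Sending a complex bundle $(E,I_E)$ to $[I_E,-I_E]$ defines a homomorphism $K^0(M)\to KO^{-2}(M)$. We set
$$o(J)=[J_+,-J_-]\in\operatorname{coker}\big(K^0(M)\to KO^{-2}(M)\big).$$

\begin{thm}\label{thm:obstruction}
A compact generalized complex manifold $(M,J)$ is a Poisson transversal in a holomorphic Poisson manifold if and only if $o(J)=0$. Moreover, $2\,o(J)=0$ always holds.
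\end{thm}

\begin{proof}
Maximal isotropic subbundles of a complex quadratic bundle correspond to orthogonal complex structures on a positive definite real form. For $\TT_\C M$ we use the real form $C_+\oplus\im C_-\cong TM\oplus TM$. Then $L$ corresponds to $J_+\oplus J_-$, while $\TC^*M$ corresponds to $(X,Y)\mapsto(Y,-X)$. The latter anticommutes with $(-J_-)\oplus J_-$, and anticommuting complex structures are homotopic. Likewise, the subbundles $E$ and $E^*$ of $E\oplus E^*$ correspond to $I_E$ and $-I_E$. By Proposition~\ref{prop:homotopy}, $L$ is stably Poisson if and only if
$$J_+\oplus J_-\oplus I_E\;\simeq\;(-J_-)\oplus J_-\oplus(-I_E)$$
for some $E$. Allowing a further common summand $(F,I_F)$ changes nothing: we can enlarge it to $F\oplus\bar F$, whose complex structure is homotopic to its opposite, and include it in $E$. So the condition is $o(J)=0$, and Theorem~\ref{thm:transversal} applies. The same argument, applied to $L\oplus L$, gives $2\,o(J)=0$ by Lemma~\ref{lem:double}.
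\end{proof}

\begin{cor}
Every compact generalized complex four-manifold is a Poisson transversal in a Stein holomorphic Poisson manifold.
\end{cor}

\begin{proof}
The only nonzero homotopy groups of $O/U$ in degrees at most $5$ are $\pi_0=\Z/2$ and $\pi_2=\Z$. On a connected four-manifold, a class $[I,I']$ is thus determined by the relative orientation of $I$ and $I'$ and by its primary difference class in $H^2(M;\Z)$. For a line bundle $E$, the pair $[I_E,-I_E]$ has opposite orientations and difference class $\pm c_1(E)$. Hence $K^0(M)\to KO^{-2}(M)$ is onto.
\end{proof}

In higher dimensions the obstruction does occur, so ``split'' cannot be replaced by ``transverse'' in Theorem~\ref{thm:main}.

\begin{prop}
There is a generalized complex manifold, homotopy equivalent to $S^7$, which is not a Poisson transversal in any holomorphic Poisson manifold.
\end{prop}

\begin{proof}
Let $G=SO(9,\C)$ and let $\LL$ be its Cartan--Dirac structure, a holomorphic Dirac structure for the bracket twisted by the Cartan 3-form. There is an isometric trivialization of $T^{1,0}G\oplus T^{*1,0}G$ by $\mfg\oplus\mfg$, with opposite invariant forms on the two summands, in which $\LL$ is the diagonal and $T^{*1,0}_gG$ is the graph of $\Ad_g$ \cite{ABM}. Let $f:S^7\to SO(9)\subset G$ generate $\pi_7(SO(9))=\Z$.

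\emph{Step 1: $f^*\LL$ is not stably Poisson.} The real bundle on $S^8$ with clutching map $f$ has class $9+x$, where $x$ generates $\widetilde{KO}(S^8)$. From $x^2=0$ and $\psi^2x=16x$ we get $\lambda^2x=-8x$. Its second exterior power therefore has reduced class $9x-8x=x$. In other words, $\Ad\circ f$ generates $\pi_7(O)$. Since $\pi_6(U)=0$, it has nonzero image in $\pi_7(O/U)=\Z/2$. Thus, in the above trivialization, $f^*T^{*1,0}G$ is a stably essential family of maximal isotropic subspaces, whereas $f^*\LL$ is constant. Every complex bundle on $S^7$ is stably trivial, so Proposition~\ref{prop:homotopy} proves the claim.

\emph{Step 2: removing the twist.} Let $N$ be the product of $S^7$ with a small ball in $\mfg$, and let $q:N\to G$ be the submersion $q(s,u)=f(s)\exp u$. The Cartan form pulls back to an exact form. Hence $\Lambda=e^{\varpi}q^!\widehat\LL$ is an untwisted complex Dirac structure for a suitable complex 2-form $\varpi$.

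\emph{Step 3: making it generalized complex.} If a maximal isotropic subbundle $\Lambda'$ satisfies $\rho(\Lambda')+\rho(\bar\Lambda')=\TC$, then
$$D(\Lambda')=\{X+\IM\xi\mid X+\xi\in\Lambda',\ X\text{ real}\}$$
is a real maximal isotropic subbundle, and $\Lambda'\cap\bar\Lambda'=0$ if and only if $D(\Lambda')\cap T=0$. This construction commutes with backward images by submersions, and $D(e^b\Lambda')=e^{\IM b}D(\Lambda')$.

The map $X+\xi\mapsto X+\bar X+\IM\xi$ identifies $T^{1,0}G\oplus T^{*1,0}G$, equipped with $\IM\ip{\cdot}{\cdot}$, with $\TT G$. It carries $\LL$ to $D(\widehat\LL)$ and $T^{*1,0}G$ to $T^*G$. A positive definite real form is isotropic for $\IM\ip{\cdot}{\cdot}$ and complementary to both. So $D(\widehat\LL)$ is homotopic to $T^*G$.

Proposition~\ref{prop:homotopy} and Lemma~\ref{lem:linear}(1),(2) hold over $\R$ with the same proofs. Up to a 2-form, $D(\Lambda)$ is the sum of $q^*D(\widehat\LL)$ and $\ker q_*$, so it is stably Poisson along $S^7$. Formula \eqref{eq:Omega} then gives a real vector bundle $p:\nu\to N$ and an exact real 2-form $\omega$ on $\nu$ such that $e^\omega p^!D(\Lambda)\cap T\nu=0$ along $S^7$. Hence $L=e^{\im\omega}p^!\Lambda$ is generalized complex on a tubular neighborhood $M$ of $S^7$ in $\nu$.

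Along $S^7$, $L$ has the form $e^b(f^*\LL\oplus F)$ for some bundle $F$. By Step 1 it is not stably Poisson, and Theorem~\ref{thm:transversal} concludes the proof.
\end{proof}

\begin{rmk}
We do not know a compact generalized complex manifold with $o(J)\ne0$.
\end{rmk}

\section{Embedding of invariant structures}

The constructions above are compatible with compact symmetry groups.

\begin{thm}\label{thm:equivariant}
Let a compact Lie group $G$ act on a compact manifold $M$, preserving a generalized complex structure $J$. Then, in Theorem~\ref{thm:main}, one can arrange that $G$ acts on $P$ by holomorphic Poisson automorphisms and that the embedding is equivariant.
\end{thm}

\begin{proof}
We may assume that the action is analytic \cite{Illman}. By averaging, equivariant smooth maps to representations and invariant smooth tensors can be approximated by analytic ones with the same symmetry. In particular, we may realize $M$ as an invariant analytic submanifold of an orthogonal representation $\R^r$.

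The operator $\QQ$ is then equivariant. Carry out one step of the proof of Proposition~\ref{prop:gauge}, with $D=M$, in the spaces of invariant sections. This gives an invariant $v=Y+\alpha$ for which $J_v$ is analytic, and $\varphi_v$ is equivariant. In Lemma~\ref{lem:exact}, take for $y$ the inclusion $M\subset\R^r$ and for $x$ the vector field dual to $\alpha$. Both are equivariant. We are thus reduced to the case of analytic $J$.

In that case $L_{1/2}\oplus L_{1/2}$ is analytic and invariant on $M\times M$. The pair $(E,b)$ produced by Lemmas~\ref{lem:double} and~\ref{lem:linear}(1) is canonical, and it extends equivariantly to an invariant tubular neighborhood $N$ of the diagonal. In Proposition~\ref{prop:embed}, we may therefore take $\C^m$ to be a representation, and the idempotent and the coefficients $(\gamma_k)$, $(c_{kl})$ to be equivariant. The action extends holomorphically to a neighborhood of the diagonal in $\mathcal{E}$, where it preserves $\Omega$, $p^!\LL$, and hence $\sigma$. The squared distance to the diagonal, for an invariant Hermitian metric, is strictly plurisubharmonic near this compact totally real submanifold. A small sublevel set is the required invariant Stein manifold $P$.
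\end{proof}

\begin{cor}
In the situation of Theorem~\ref{thm:equivariant}, let $M_0\subset M$ be an invariant submanifold on which $G$ acts freely and which satisfies the hypothesis of \cite[Theorem 4.6]{SX}. Then $M_0$ satisfies the same hypothesis as a submanifold of $(P,\sigma)$, and the two reductions give the same generalized complex structure on $M_0/G$.
\end{cor}

\begin{proof}
Let $\mathcal{F}$ be the foliation of $M_0$ by orbits. Let $B_M$ and $B_P$ denote the bundles $TM_0\oplus(T\mathcal{F})^0$ formed in $M$ and in $P$. The hypothesis says that every element of $\TT(M_0/G)$ is the projection of a value of a smooth local section of $B_M\cap JB_M$. By \cite[Theorem 5.1]{SX}, the reduced structure is obtained by applying $J$ to such lifts. The splitting $\lambda$ defines a smooth bundle map $\TT M\to\TT P|_M$ by $\RE e\mapsto\RE\lambda(e)$ for $e\in L$. This map intertwines the two generalized complex structures, carries $B_M$ into $B_P$, and commutes with the projections to $\TT(M_0/G)$. Both assertions follow.
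\end{proof}

\end{document}
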